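# Denominators of intertwining operators and the Jantzen length of standard modules in Vogan L-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heiermann proved that a standard module of a reductive p-adic group is irreducible whenever a related generic standard module is irreducible. We show that this is the lowest case of an inequality that holds for every parameter: the Jantzen filtration is never longer than that of the related generic module. We compute the generic length as the order of the pole of the adjoint L-function at 1. The proof bounds all poles of the standard intertwining operators, for generic and non-generic inducing data. In particular, it proves the holomorphy conjecture of Casselman and Shahidi for all quasi-split p-adic groups.

## 1. Introduction

Let $G$ be the group of points of a connected reductive group over a non-archimedean local field $F$. For a Levi subgroup $M$, put $\mathfrak a_M^*=X^*(M)_F\otimes\mathbb R$ and $\mathfrak z_M=\mathfrak a_M^*\otimes\mathbb C$. Each $\lambda\in\mathfrak z_M$ defines an unramified character $\chi_\lambda$, and we write $\pi_\lambda=\pi\otimes\chi_\lambda$. For parabolic subgroups $P,Q$ with Levi factor $M$, let
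$$J_{Q|P}(\pi_\lambda):i_P^G\pi_\lambda\to i_Q^G\pi_\lambda$$
be the standard intertwining operator. It is meromorphic in $\lambda$.

A *standard module* is a representation $I=I(P,\tau,\nu)=i_P^G\tau_\nu$, with $\tau$ irreducible tempered and $\nu$ in the open positive chamber of $P$. The operator $J(t)=J_{\bar P|P}(\tau_{(1+t)\nu})$ is holomorphic at $t=0$, and the image of $J(0)$ is the Langlands quotient.

The Jantzen filtration $I=I^0\supset I^1\supset\cdots$ is defined by letting $I^n$ consist of the values $f(0)$ of holomorphic sections with $J(t)f(t)=O(t^n)$. We define the *Jantzen length*
$$\ell(I)=\max\{n:I^n\neq0\}.$$
By the theory of elementary divisors, $\ell(I)$ is the order of the pole of $J(t)^{-1}$ at $0$. Since $I/I^1$ is the Langlands quotient, **$I$ is irreducible if and only if $\ell(I)=0$.**

### 1.1 Previous results

Mœglin and Waldspurger [MW] proved, for orthogonal and symplectic groups, that all standard modules in a generic Vogan L-packet are irreducible. Heiermann [He] proved a general transfer theorem: $\ell(I')=0$ implies $\ell(I)=0$ whenever $I$ is related to a generic standard module $I'$. Together with the standard module conjecture [HM, HO], this covers the classical groups. Gan and Ichino [GI] also treated unitary groups, and characterized generic packets by the regularity of the adjoint L-function at 1. These results give no bound for the other packets.

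For generic $\tau$, Casselman and Shahidi [CS] made two further conjectures. Their generalized injectivity conjecture was proved by Solleveld [S2], after work of Dijols. Their holomorphy conjecture [CS, p. 563] says that the intertwining operator divided by the Langlands–Shahidi L-factors is entire. Luo [Luo] proved it for groups of classical type. I know of no earlier proof covering the exceptional groups.

Droschl [Dr] has bounded the poles of intertwining operators for arbitrary irreducible representations of general linear groups. Ciubotaru [Ci] has proved the Jantzen conjecture for graded Hecke algebras with equal parameters. His formula bounds Jantzen layers by codimensions of orbits, so it offers another route to the equal-parameter case of our Hecke algebra estimate. That is the case used for Theorem B. It does not cover the unequal parameters that occur for non-generic members of a packet.

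### 1.2 New results

We first recall Heiermann's relation. Let $\operatorname{char}F=0$ and let $G'$ be quasi-split. Suppose that the relative based root datum of $G$ is identified with that of $G'$ along a standard Levi subgroup; for instance, $G'$ may be the quasi-split inner form of $G$. Each standard Levi subgroup $M$ then corresponds to some $M'$, and $\mathfrak a_M^*=\mathfrak a_{M'}^*$ compatibly with roots and coroots.

Let $\tau'$ be generic. The standard modules $I(P,\tau,\nu)$ and $I(P',\tau',\nu)$ are *related* if there are corresponding Levi subgroups $L\subset M$ and $L'\subset M'$, a unitary supercuspidal representation $\sigma$ of $L$, a generic discrete series representation $\sigma'$ of $L'$, and $\lambda_0\in\mathfrak a_L^*$ such that:

- $\tau$ and $\tau'$ are subquotients of the representations induced from $\sigma_{\lambda_0}$ and $\sigma'_{\lambda_0}$;
- the Harish-Chandra functions $\mu^G(\sigma_\lambda)$ and $\mu^{G'}(\sigma'_\lambda)$ are proportional.

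These are the $\mu$-functions of the ambient groups, as in [He, Lemma 2.4] and as used in the proof of [He, Theorem 2.7].

**Theorem A.** *If $I$ is related to the generic standard module $I'$, then $\ell(I)\le\ell(I')$.*

Heiermann's theorem is the case $\ell(I')=0$.

To compute $\ell(I')$, identify $\mathfrak z_M$ with $\operatorname{Lie}Z(\hat M)^{W_F}$. For a nonzero weight $b$ of $\mathfrak z_M$ on $\hat{\mathfrak g}$, let $r_b$ be the representation of ${}^LM$ on the weight space. Write $b>_P0$ if $b$ is positive on the chamber of $P$. For maximal $P$, the $r_b$ with $b>_P0$ are Shahidi's $r_1,\dots,r_m$, or their contragredients in some conventions. Our convention is fixed by (S3) in §6.

**Theorem B.** *Let $\operatorname{char}F=0$, let $G$ be any quasi-split group, and let $\tau$ be an irreducible generic tempered representation of $M$. Let $L(s,\tau,r_b)$ denote Shahidi's L-factors.*

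1. *The operator $\prod_{b>_P0}L(b(\lambda),\tau,r_b)^{-1}\cdot J_{\bar P|P}(\tau_\lambda)$ is entire on $\mathfrak z_M$. If $P$ is maximal, it is nowhere zero.*
2. *The length $\ell(I(P,\tau,\nu))$ equals the order of the pole at $s=1$ of $\prod_{b<_P0}L(s+b(\nu),\tau,r_b)$.*

Part 1 is the Casselman–Shahidi holomorphy conjecture. Theorems A and B assume nothing about the local Langlands correspondence.

The third theorem allows any $F$, any $G$, and non-generic representations. For a parameter $\phi:W_F\times SL_2(\mathbb C)\to{}^LM$, put
$$\phi_\lambda(w,x)=|w|^\lambda\phi(w,x),\qquad \phi^{ss}(w)=\phi\big(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\big).$$
Let $r_{Q|P}$ be the sum of the $r_b$ with $b>_P0$ and $b<_Q0$. For a reduced root $\alpha$, let $r_{[\alpha]}$ be the sum of the $r_b$ with $b\in\mathbb R\alpha^\vee$.

**Definition.** Let $\tau$ be an irreducible tempered representation of $M$ with cuspidal support $(L,\sigma_{\lambda_0})$, where $\sigma$ is unitary and $\lambda_0$ is real. A tempered parameter $\phi$ of $M$ is *compatible* with $\tau$ if there is a discrete tempered parameter $\eta$ of $L$ such that:

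- **(C1)** $\phi^{ss}$ is $\hat M$-conjugate to $(\eta_{\lambda_0})^{ss}$;
- **(C2)** for each reduced root $\alpha$ of $(G,L)$, the rank-one function $\mu_\alpha(\sigma_\lambda)$ has the same divisor on $\mathfrak z_L$ as $L(1,\eta_\lambda,r_{[\alpha]})/L(0,\eta_\lambda,r_{[\alpha]})$.

In that case we also call $\phi_\nu$ compatible with any Langlands quotient having data $(\tau,\nu)$.

These are two standard desiderata: compatibility with cuspidal support, and Langlands' formula for the Plancherel measure. For classical groups and their pure inner forms in characteristic 0, they follow from the endoscopic classification and Mœglin's description of cuspidal supports and reducibility points. See [He, Annex], [He2] and [Mo].

**Theorem C.** *Let $F$ and $G$ be arbitrary.*

1. *Let $\pi$ be an irreducible representation of $M$ with a compatible parameter $\phi$. Then $L(0,\phi_\lambda,r_{Q|P})^{-1}J_{Q|P}(\pi_\lambda)$ is entire for all $P,Q$.*
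2. *Let $I=I(P,\tau,\nu)$, and let $\phi$ be compatible with $\tau$. Let $d$ be the order of the pole of $L(s,\phi_\nu,\mathrm{Ad})$ at $s=1$. Let $d_0$ be the order of the pole of $L(s,\phi_\nu,r_{P|\bar P})$ at $s=0$. Then*
$$d-d_0\le\ell(I)\le d.$$
*If $\operatorname{char}F=0$, $G$ is quasi-split, $\tau$ is generic and $\eta$ is trivial on $SL_2(\mathbb C)$, then $\ell(I)=d$.*
3. *If, in part 1, $L(s,\phi,\hat{\mathfrak g}/\hat{\mathfrak m})$ is regular at $s=1$, then $i_P^G\pi$ is semisimple. Its summands are described in §7.*

For classical groups, tempered packets have generic members, and generic supercuspidals have parameters trivial on $SL_2(\mathbb C)$. So for every Vogan L-packet of a classical group, **the maximum of the Jantzen lengths of its standard modules equals the order of the pole of the adjoint L-function at 1.** The results of [MW, He, GI] on generic packets are the case of order zero.

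### 1.3 Method

We pass to graded Hecke algebras by Solleveld's equivalence [S1], and use Lusztig's geometric modules [L1, L3]. As in [W, §IV], we regard an intertwining operator as a splitting of the open Bruhat cell in a Jacquet module.

There are two main steps. Section 3 shows that an identity of $\mu$-functions already forces the existence of a cuspidal local system. Section 4 constructs the splitting, multiplied by exactly the inverse L-factor, by restricting to an open vector bundle inside a generalized Springer fibre.

## 2. Models and the main estimate

For meromorphic functions, write $f\approx g$ if $f/g$ is holomorphic and nonzero near every real point. Fix Weyl-invariant inner products on the spaces $\mathfrak a_M^*$. A reduced root $\alpha$ of $(G,M)$ has a coroot $\alpha^\vee$, which is a linear form on $\mathfrak z_M$. It also determines a Levi subgroup $M_\alpha$ in which $M$ is maximal.

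We use the following standard facts [W, §§IV–V], [Si]. Positive constants in $\mu$ are ignored.

**(J1)** The operator $J_{Q|P}$ is a product of operators induced from the groups $M_\alpha$, one for each wall separating $P$ from $Q$. Each factor depends only on $\alpha^\vee(\lambda)$. Moreover,
$$J_{P_3|P_2}J_{P_2|P_1}=\Big(\prod\mu_\alpha^{-1}\Big)J_{P_3|P_1},$$
where the product runs over the walls crossed twice. We put $\mu=\prod_{\alpha>0}\mu_\alpha$.

**(J2)** The operators are functorial and compatible with induction in stages. In particular, if $\tau$ has cuspidal support $(L,\sigma_{\lambda_0})$, then $\mu(\tau_\lambda)=\prod\mu_\alpha(\sigma_{\lambda_0+\lambda})$. This product runs over the positive reduced roots of $(G,L)$ outside $M$.

**(J3)** If $f$ is supported in the open cell $P\bar U$, then $(J_{\bar P|P}f)(1)=\int_{\bar U}f$. In particular, $J_{\bar P|P}$ is never the zero operator.

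**(J4)** Let $\sigma$ be a unitary supercuspidal representation of $L$, and put $R=\{\alpha:\mu_\alpha(\sigma)=0\}$. For $\alpha\notin R$ we have $\mu_\alpha(\sigma_\lambda)\approx1$. For $\alpha\in R$ there is $k_\alpha>0$ with
$$\mu_\alpha(\sigma_\lambda)\approx\frac{\alpha^\vee(\lambda)^2}{\alpha^\vee(\lambda)^2-k_\alpha^2}.$$
After rescaling, $R$ is a root system. Its Weyl group $W(R)\subset N_G(L)/L$ fixes $\sigma$; see [S1].

Let $X$ be a semisimple module for the product of an abelian Lie algebra and $\mathfrak{sl}_2$. The notation $(b,j)\in X$ runs over its irreducible summands, with multiplicity, where $b$ is the weight and $2j+1$ is the dimension. Put
$$\Delta(x,X)=\det(x\mid X)/\det(1+x\mid X).$$
If $h$ is the neutral element of $\mathfrak{sl}_2$, a telescoping product gives
$$\Delta(h/2+\lambda,\,X\oplus X^*)=\prod_{(b,j)\in X}\frac{b(\lambda)^2-j^2}{b(\lambda)^2-(j+1)^2}.\tag{2.1}$$
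We allow the zero $\mathfrak{sl}_2$-triple throughout.

**Definition 2.1.** Let $\sigma$ be as in (J4), and put $\mathfrak z=\mathfrak z_L$. A *model* for $(G,\sigma)$ consists of a complex reductive Lie algebra $\mathfrak h$, a Levi subalgebra $\mathfrak l$ whose centre is identified with $\mathfrak z$, and a triple $(e,h_e,f_e)$ in $\mathfrak l$ with $e$ distinguished in $\mathfrak l$. Let $\mathfrak h_\alpha$ be the centralizer of $\ker\alpha^\vee\subset\mathfrak z$. We require:

- **(M1)** every weight of $\mathfrak z$ on $\mathfrak h/\mathfrak l$ is a real multiple of some $\alpha^\vee$, and $\mathfrak z\cap[\mathfrak h_\alpha,\mathfrak h_\alpha]\subset\mathbb C\alpha$ for all $\alpha$;
- **(M2)** $\mu_\alpha(\sigma_\lambda)\approx\Delta(h_e/2+\lambda,\mathfrak h_\alpha/\mathfrak l)$ for all $\alpha$.

A parabolic subgroup $P=MU$ with $M\supset L$ gives a decomposition $\mathfrak h=\bar{\mathfrak u}\oplus\mathfrak m\oplus\mathfrak u$. Here $\mathfrak m$ is the centralizer of $\mathfrak z_M$, and the weights of $\mathfrak u$ are positive on the chamber of $P$.

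**Theorem 2.2.** *Fix a model for $(G,\sigma)$. Let $\tau$ be an irreducible tempered representation of $M$ with cuspidal support $(L,\sigma_{\lambda_0})$, where $\lambda_0$ is real.*

*(a) The element $h=h_e+2\lambda_0$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\mathfrak m$. We decompose $\mathfrak u$ under $\mathfrak z_M$ and this triple.*

*(b) Let $\nu,\xi\in\mathfrak a_M^*$, with $\xi$ regular, and put*
$$D(t)=\prod_{(b,j)\in\mathfrak u}\big(j+b(\nu+t\xi)\big).$$
*Then $D(t)J_{\bar P|P}(\tau_{\nu+t\xi})$ is holomorphic at $t=0$.*

*(c) For $\nu$ in the positive chamber, put*
$$d=\#\{(b,j)\in\mathfrak u:b(\nu)=j+1\},\qquad d_0=\#\{(b,j)\in\mathfrak u:b(\nu)=j\}.$$
*Then $d-d_0\le\ell(I(P,\tau,\nu))\le d$.*

Sections 3–5 prove this theorem. Simple ideals of $\mathfrak h$ contained in $\mathfrak l$ act trivially on $\mathfrak h/\mathfrak l$. We may delete them, and restore their part of the triple at the end. So in §§3–5 we assume that there are none.

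Let $H$ be the product of a torus and a simply connected semisimple group, with Lie algebra $\mathfrak h$. Let $H_L\subset H_M$ be the Levi subgroups with Lie algebras $\mathfrak l\subset\mathfrak m$.

## 3. Every model is cuspidal

**Proposition 3.1.** *The $H_L$-orbit of $e$ carries an irreducible equivariant cuspidal local system. Moreover, $\mathfrak h_\alpha\ne\mathfrak l$ if and only if $\alpha\in R$.*

*For $\alpha\in R$, let $a$ be the smallest weight of $\mathfrak h$ in $\mathbb R_{>0}\alpha^\vee$. Let $c_a-2$ be the largest exponent for which the power of $\operatorname{ad}e$ is nonzero on $\mathfrak h^a\oplus\mathfrak h^{2a}$. Then $2a/c_a=\alpha^\vee/k_\alpha$.*

The integer $c_a$ is Lusztig's parameter [L3, 1.6].

*Proof.* **Step 1: a tiling condition.** Suppose $\mathfrak h_\alpha\neq\mathfrak l$. Then $\mathfrak l$ is a maximal Levi subalgebra of $\mathfrak h_\alpha$. Let $\mathfrak n_i$ be the weight space of $ia$, for $i\ge1$. To each $\mathfrak{sl}_2$-summand of $\mathfrak n_i$ of dimension $2j+1$, attach the interval $[j/i,(j+1)/i)$.

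Use the coordinate $s=a(\lambda)$. By (2.1), such a summand contributes to the right side of (M2) the factor
$$\frac{s^2-(j/i)^2}{s^2-((j+1)/i)^2}.$$
The largest right endpoint gives a pole, so $\alpha\in R$. Conversely, if $\mathfrak h_\alpha=\mathfrak l$, then (M2) gives $\alpha\notin R$.

By (J4), the product of these factors is $s^2/(s^2-k^2)$ for some $k>0$. Thus the sum of the indicator functions of our intervals has the same jumps as the indicator function of $[0,k)$. Hence
$$\text{the intervals are disjoint and their union is }[0,k).\tag{T}$$

Let $j_i$ be the largest $j$ occurring in $\mathfrak n_i$. Since $\mathfrak n_1$ generates the nilradical, $j_i\le ij_1$. So the last interval comes from $\mathfrak n_1$. This observation and integration of $2s\,ds$ over (T) give
$$k=j_1+1,\qquad k^2=\sum_i\frac{\dim\mathfrak n_i}{i^2}.\tag{3.1}$$
In particular, $2k$ is an integer.

**Step 2: the simple ideal of $\mathfrak h_\alpha$ not contained in $\mathfrak l$ is classical.** Put $d_i=\dim\mathfrak n_i$. For the maximal parabolic subalgebras of the exceptional algebras, the sequences $(d_1,d_2,\dots)$ are as follows.

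| Type | Sequences |
|---|---|
| $G_2$ | (4,1), (2,1,2) |
| $F_4$ | (14,1), (8,7), (12,6,2), (6,9,2,3) |
| $E_6$ | (16), (20,1), (20,5), (18,9,2) |
| $E_7$ | (27), (32,1), (32,10), (35,7), (30,15,2), (30,15,5), (24,18,8,3) |
| $E_8$ | (56,1), (64,14), (54,27,2), (56,28,8), (48,30,16,3), (42,35,14,7), (40,30,20,10,4), (30,30,20,15,6,5) |

Whenever $d_3\ne0$, the number $4d_3+d_6$ is prime to 3. Then $4k^2=\sum4d_i/i^2$ is not an integer, which is impossible.

In the other cases, $4k^2=4d_1+d_2$ takes the values
$$17;\quad 57,\ 39;\quad 64,\ 81,\ 85;\quad 108,\ 129,\ 138,\ 147;\quad 225,\ 270.$$
Only three are squares. In each of these cases, (3.1) requires the largest eigenvalue $2j_1$ of $h_e$ on $\mathfrak n_1$ to equal $2k-2$. We compute $2j_1$ by evaluating the highest weight of $\mathfrak n_1$ on the distinguished weighted Dynkin diagrams [CM].

- For $D_5\subset E_6$, the required value is 6. The partitions $(9,1)$ and $(7,3)$ give 10 and 7.
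- For $A_5\subset E_6$, the required value is 7. The regular orbit gives 9.
- For $E_7\subset E_8$, the required value is 13. The six distinguished orbits give $27,21,17,15,11,9$.

So no exceptional case occurs.

**Step 3: the classical cases.** Write $[n]$ for the irreducible $\mathfrak{sl}_2$-module of dimension $n$. For $\mathfrak{gl}_n\times\mathfrak{gl}_{n'}\subset\mathfrak{gl}_{n+n'}$, condition (T) forces $[n]\otimes[n']$ to contain $[1]$. Thus $n=n'$.

In symplectic or orthogonal type, write the Levi subalgebra as $\mathfrak{gl}_n\times\mathfrak{sp}(V)$ or $\mathfrak{gl}_n\times\mathfrak{so}(V)$, allowing $V=0$. The nilradical has $[n]\otimes V$ in degree 1, and respectively $S^2[n]$ or $\Lambda^2[n]$ in degree 2. When $V=0$, this grading only rescales (T).

The degree-2 intervals are separated by gaps of length $1/2$, and the first starts at $0$ or $1/2$. The degree-1 intervals have length 1, so they cannot fill a gap of length $1/2$. Hence the degree-2 part is $0$ or $[1]$. Condition (T) now determines $V$, and leaves three families indexed by $p\geq0$:

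- symplectic, $n=1$, and $V=[2]+[4]+\dots+[2p]$;
- orthogonal, $n=1$, and $V=[1]+[3]+\dots+[2p-1]$;
- orthogonal, $n=2$, and $V=[2p-1]+[2p-5]+\cdots$, of dimension $p(p+1)/2$.

In every case $e$ acts trivially on $\mathfrak n_2$. So $c_a=2j_1+2=2k$, which proves the formula for the parameters.

**Step 4: arbitrary corank.** We treat each simple ideal separately, so let $\mathfrak h$ be simple. The case $\mathfrak l=\mathfrak z$ is clear.

If $\mathfrak h$ is classical, Step 3 shows that all general linear blocks of $\mathfrak l$ have the same size $n$. Outside type $A$, it also shows that $(n,V)$ belongs to one of the three families. These are the classical cuspidal data in Lusztig's list [L1, 2.13].

Let $\mathfrak h$ be exceptional, with Bourbaki numbering. Colour the nodes of $\mathfrak l$ black and the others white. Both colours occur. For a white node $v$, let $\mathcal D_v$ be the component containing $v$ of the diagram formed by $v$ and the black nodes. By Steps 2 and 3, the only possibilities are:

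- $A_{2n-1}$, with $v$ in the middle;
- $B_2$, $B_3$, $D_5$ or $D_7$, with $v$ the second node.

This excludes $G_2$. In $F_4$, an end node adjacent to a black node must be black, and at most two nodes are black. The remaining black sets are $\{1\},\{4\},\{1,4\},\{1,2\},\{3,4\}$. Each produces $A_2$, or $B_3$ marked at an end, or $C_3$. So $F_4$ is excluded too.

In type $E$, every white node has zero or two black neighbours. Suppose first that node 4 is black. Then node 2 is black.

- If node 3 is black, so is node 1. The first white node $v\ge5$ then has $\mathcal D_v\supset E_6$, which is impossible.
- If node 3 is white, then $\mathcal D_3$ must be $D_5$. So node 5 is black and node 6 is white. Now $\mathcal D_6$ is a path with three nodes on one side of node 6 and at most two on the other, which is impossible.

Thus node 4 is white. An arm of the diagram that starts white is entirely white, so exactly two arms start black. Then $\mathcal D_4=A_{2n-1}$ with $n\ge2$. Both of these arms consist of black strings of length $n-1$ separated by single white nodes. Therefore $n$ divides the length plus one of each of them.

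The arm lengths plus one are $(2,3,3)$ for $E_6$, $(2,3,4)$ for $E_7$, and $(2,3,5)$ for $E_8$. The only possibilities are the black sets $\{1,3,5,6\}$ in $E_6$ and $\{2,5,7\}$ in $E_7$. In both cases $e$ is regular in $\mathfrak l$, and both are in Lusztig's list. ∎

## 4. A splitting for graded Hecke algebras

Choose a parabolic subgroup $P_L\subset P$ with Levi factor $L$. It determines a positive system $R^+$ and parabolic subalgebras $\mathfrak p\subset\mathfrak q=\mathfrak m\oplus\mathfrak u$ of $\mathfrak h$. Let $R_M\subset R$ consist of the roots that occur in $M$.

The graded Hecke algebra $\mathbb H$ is generated by $\mathbb C[\mathfrak z]$ and $W(R)$, subject to
$$s_\alpha f-({}^{s_\alpha}f)s_\alpha=k_\alpha\frac{f-{}^{s_\alpha}f}{\alpha^\vee}\qquad(\alpha\text{ simple}).$$
Let $\mathbb H_M$ be the subalgebra generated by $\mathbb C[\mathfrak z]$ and $W(R_M)$. An $\mathbb H_M$-module with real weights is *tempered* if its weights lie in $-\sum_{\alpha\in R_M^+}\mathbb R_{\ge0}\alpha$.

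By (M1), the reflections $s_\alpha$ agree with those of $N_H(H_L)/H_L$. By Proposition 3.1, changing the signs of the simple reflections identifies $\mathbb H$ with Lusztig's algebra $\mathbf H$ [L3, 1.7] specialized at $\mathbf r=-1/2$. With this sign of $\mathbf r$, our tempered modules are tempered in the sense of [L3, 1.20].

Let $y\in\mathfrak m$ be nilpotent. Let $\mathcal P_y$ be the variety of conjugates of $\mathfrak p$ that contain $y$ and in whose reductive quotient $y$ maps into the cuspidal orbit. It carries a local system $\dot{\mathcal L}$. Let $\mathcal P_y^*$ be the closed subvariety of those conjugates contained in $\mathfrak q$. Let $C$ be a maximal torus of
$$\{(g,z)\in H_M\times\mathbb C^\times:\operatorname{Ad}(g)y=z^2y\}.$$
We use three results of Lusztig. Homology means equivariant Borel–Moore homology.

**(H1)** [L3, 1.11, 1.12, 1.16]. The space $H_*^C(\mathcal P_y,\dot{\mathcal L})$ is an $\mathbf H$-module. The space $H_*^C(\mathcal P_y^*,\dot{\mathcal L})$ is a module for the parabolic subalgebra $\mathbf H_M$. These actions commute with $H_C^*(\mathrm{pt})=\mathbb C[\operatorname{Lie}C]$. The algebra $\mathbb C[\mathfrak z]$ acts by multiplication with equivariant cohomology classes. Push-forward from $\mathcal P_y^*$ to $\mathcal P_y$ is $\mathbf H_M$-linear.

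**(H2)** [L3, Theorems 1.15, 1.21]. Let $E_{y,x}$ be the specialization of $H_*^C(\mathcal P_y^*,\dot{\mathcal L})$ at $(x,-1/2)$. Every simple tempered $\mathbb H_M$-module with real weights is a direct summand of some $E_{y,x}$ with $x\in[\mathfrak m,\mathfrak m]$. Moreover, there is a triple $(y,h,f)$ such that $x+h/2$ centralizes the triple and has purely imaginary eigenvalues on $\mathfrak m$.

**(H3)** [L1, §8]; see also [S2, §1]. The central character of a nonzero $E_{y,x}$ consists of the $\lambda\in\mathfrak z$ for which $\lambda-h_e/2$ is $H_M$-conjugate to $x$.

For an $\mathbb H_M$-module $E$, let $E_t$ be $E\otimes\mathbb C[t]$ twisted by $\nu+t\xi$. This means that $f\in\mathbb C[\mathfrak z]$ acts through $f(\,\cdot+\nu+t\xi)$, while the action of $W(R_M)$ is unchanged.

**Proposition 4.1.** *Let $E$ be a simple tempered $\mathbb H_M$-module with real central character $W(R_M)\lambda_0$. Then $h_e+2\lambda_0$ is the neutral element of a triple in $\mathfrak m$. With $D(t)$ as in Theorem 2.2, there is a $\mathbb C[\mathfrak z]\otimes\mathbb C[t]$-linear map*
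$$\kappa:\mathbb H\otimes_{\mathbb H_M}E_t\to E_t\quad\text{such that}\quad\kappa(1\otimes v)=D(t)v.$$

*Proof.* Choose $y,x,h$ as in (H2). By (H3), $x$ has real eigenvalues. So $x+h/2$ has eigenvalues that are both real and purely imaginary, and therefore $x=-h/2$. Thus $-h$ is conjugate to $2\lambda_0-h_e$.

Now $h$ is $H_M$-conjugate to $-h$, and $h_e$ is $H_L$-conjugate to $-h_e$. Hence $h$ is $H_M$-conjugate to $h_e+2\lambda_0$. This proves the first assertion. Conjugation by $H_M$ does not change the pairs $(b,j)\in\mathfrak u$.

Choose $C$ with $(h,1)\in\operatorname{Lie}C$. Base change the two homology groups along
$$t\longmapsto(-h/2+\nu+t\xi,\,-1/2)\in\operatorname{Lie}C.$$
Call the results $\mathcal E$ for $\mathcal P_y$ and $\mathcal E^*$ for $\mathcal P_y^*$. The connected centre of $H_M$ acts trivially on $\mathcal P_y^*$. The Künneth formula therefore gives $\mathcal E^*=(E_{y,-h/2})_t$, so $E_t$ is a direct summand of $\mathcal E^*$.

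Put $\bar N=\exp\bar{\mathfrak u}$. Each conjugate of $\mathfrak p$ lies in a unique conjugate of $\mathfrak q$. Let $\mathcal O\subset\mathcal P_y$ be the open subset on which this conjugate belongs to the big cell $\bar N\cdot\mathfrak q$.

A point of $\mathcal O$ is uniquely of the form $\operatorname{Ad}(u)\mathfrak p'$, with $u\in\bar N$ and $\mathfrak p'\subset\mathfrak q$. Since it contains $y$,
$$\operatorname{Ad}(u^{-1})y\in\mathfrak q\cap(y+\bar{\mathfrak u})=\{y\}.$$
Thus $u$ centralizes $y$, and $\mathfrak p'\in\mathcal P_y^*$. The converse is clear. Writing $\bar{\mathfrak u}^y$ for the centralizer of $y$ in $\bar{\mathfrak u}$, we obtain a $C$-equivariant isomorphism
$$\mathcal O\cong\bar{\mathfrak u}^y\times\mathcal P_y^*.$$
So $\mathcal O$ is a vector bundle with zero section $\mathcal P_y^*$. The local system and all equivariant cohomology classes on it are pulled back from the zero section.

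Restrict to $\mathcal O$ and apply the inverse Thom isomorphism. This gives a $\mathbb C[\mathfrak z]\otimes\mathbb C[t]$-linear map
$$\rho:\mathcal E\to\mathcal E^*.$$
By the self-intersection formula, the composite $\mathcal E^*\to\mathcal E\to\mathcal E^*$ is multiplication by the equivariant Euler class of $\bar{\mathfrak u}^y$.

The space $\bar{\mathfrak u}^y$ is spanned by the highest weight vectors of $\bar{\mathfrak u}\cong\mathfrak u^*$. Up to sign, its Euler class is therefore
$$\det(-h/2+\nu+t\xi\mid\bar{\mathfrak u}^y)=\prod_{(b,j)\in\mathfrak u}\big(-j-b(\nu+t\xi)\big)=\pm D(t).$$
By (H1), push-forward extends to an $\mathbb H$-linear map $\mathbb H\otimes_{\mathbb H_M}E_t\to\mathcal E$. Compose it with $\pm\rho$ and with the projection $\mathcal E^*\to E_t$. The result is $\kappa$. ∎

## 5. Proof of Theorem 2.2

We first state Solleveld's theorem [S1, Theorems B and C, with the 2023 appendix]. For $M'\in\{L,M,G\}$, let $\mathcal C_{M'}$ be the category of finite-length representations of $M'$ whose irreducible subquotients have cuspidal supports $(L,\sigma_\lambda)$ with $\lambda$ real.

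The stabilizer of $\sigma$ in $N_{M'}(L)/L$ is $W(R_{M'})\rtimes\Gamma_{M'}$, where $\Gamma_{M'}$ preserves the positive roots. There are twisted crossed products
$$\tilde{\mathbb H}_{M'}=\mathbb H_{M'}\rtimes\mathbb C[\Gamma_{M'},\natural],\qquad \mathbb H_G=\mathbb H,$$
and equivalences $\mathcal F_{M'}$ from $\mathcal C_{M'}$ to the finite-dimensional $\tilde{\mathbb H}_{M'}$-modules with real weights. They commute with parabolic induction. With $P_L\cap M$ chosen as in that theorem, $\mathcal F_M$ preserves temperedness.

For $M'=L$, the equivalence is the tautological one in the coordinate $\lambda$. It sends $\sigma\otimes\chi_{\lambda+t\xi}$, over $\mathbb C[t]/t^N$, to the rank-one module on which $f$ acts by $f(\lambda+t\xi)$. We turn Solleveld's right modules into left modules by inverting the group elements and the cocycle.

**Step 1: the deformation.** Put $\tau_N=\tau\otimes\chi_{\nu+t\xi}$, with coefficients in $\mathbb C[t]/t^N$.

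The weights of $\mathcal F_M(V)$ are the $\lambda$ for which $\operatorname{Hom}_M(i_{P_L\cap M}^M\sigma_\lambda,V)\ne0$. So the weights of $\mathcal F_M(\tau_\nu)$ are those of $\mathcal F_M(\tau)$ translated by $\nu$. Hence $\mathcal F_M(\tau_\nu)$ is the twist by $\nu$ of a simple tempered module $\tilde E$. We claim that
$$\mathcal F_M(\tau_N)\cong\tilde E_t/t^N\tilde E_t.\tag{5.1}$$

By exactness, $\varprojlim\mathcal F_M(\tau_N)$ is finite free over $\mathbb C[[t]]$. Let $Y$ be its twist by $-\nu-t\xi$, so that $Y/tY=\tilde E$.

The representation $\tau_N$ is a subquotient of the representation induced from $\sigma\otimes\chi_{\lambda_0+\nu+t\xi}$. Thus the invariant polynomials act on $Y$ by evaluation at $\lambda_0$. So $\tilde{\mathbb H}_M$ acts on $Y$ through a finite-dimensional $\mathbb C$-algebra.

Since $Y/tY$ is simple, $Y[t^{-1}]$ is simple over $\mathbb C((t))$. The radical of that algebra therefore kills $Y$. It follows that $Y\cong\tilde E\otimes\mathbb C[[t]]$, which proves (5.1).

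By Clifford theory, $\tilde E=\sum_{\gamma\in\Gamma_M}\gamma E$ for a simple $\mathbb H_M$-submodule $E$. We may choose $E$ with central character $W(R_M)\lambda_0$. It is tempered, so Proposition 4.1 proves (a).

**Step 2: extending the splitting.** Put $X=\tilde{\mathbb H}_G\otimes_{\tilde{\mathbb H}_M}\tilde E_t$. The linear function $x_\xi=(\,\cdot\,,\xi)$ is central in $\tilde{\mathbb H}_M$. It acts on $1\otimes\tilde E_t$ by a scalar of the form $\text{constant}+t(\xi,\xi)$.

On the quotient $X/(1\otimes\tilde E_t)$, its eigenvalues have the form $\text{constant}+t(w\xi,\xi)$, with $w\in N_G(L)/L$ outside $N_M(L)/L$. As $\xi$ is regular, $w\xi\ne\xi$, and so $(w\xi,\xi)<(\xi,\xi)$.

Over $\mathbb C(t)$ there is therefore a unique retraction $\mathrm{pr}$ onto $1\otimes\tilde E_t$ that commutes with $x_\xi$. It is a polynomial in $x_\xi$, so it is $\tilde{\mathbb H}_M$-linear.

We claim that $D\cdot\mathrm{pr}$ maps $X$ into $\tilde E_t$. As a $\mathbb C[\mathfrak z]$-module, $X$ is the direct sum of the translates of $\mathbb H\otimes_{\mathbb H_M}\tilde E_t$ by representatives of $\Gamma_G/\Gamma_M$. The retraction kills the nontrivial translates. The remaining summand is
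$$\sum_{\gamma\in\Gamma_M}\gamma(\mathbb H\otimes_{\mathbb H_M}E_t).$$
On $\mathbb H\otimes_{\mathbb H_M}E_t$, the same uniqueness argument gives $D\cdot\mathrm{pr}=\kappa$. The claim follows by $\Gamma_M$-equivariance.

**Step 3: returning to $G$.** By Bernstein's second adjointness [Re, VI.9], the right adjoint of $i_P^G$ is the Jacquet functor $r_{\bar P}^G$. The unit of the adjunction is the embedding
$$\iota:\tau_N\to r_{\bar P}^Gi_P^G\tau_N$$
given by the open cell. On $\mathcal C_G$, the right adjoint is the direct summand of $r_{\bar P}^G$ that lies in $\mathcal C_M$.

Our equivalences commute with induction, hence with the right adjoints and their units. Reducing $D\cdot\mathrm{pr}$ modulo $t^N$ and using (5.1), we obtain an $M$-equivariant, $t$-linear map
$$\kappa_N:r_{\bar P}^Gi_P^G\tau_N\to\tau_N,\qquad\kappa_N\iota=D.$$

Let $m$ be the order of the pole of $J_{\bar P|P}(\tau_{\nu+t\xi})$ at $0$. By Frobenius reciprocity, $t^mJ_{\bar P|P}$ gives a map $\kappa'_N$ with the same source and target. It is nonzero modulo $t$, and $\kappa'_N\iota=t^m$ by (J3).

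Suppose that $m>\operatorname{ord}_0D$. Then
$$\theta_N=\kappa'_N-(t^m/D)\kappa_N$$
is nonzero modulo $t$ and factors through $\operatorname{coker}\iota$.

By the geometric lemma, $\operatorname{coker}\iota$ has a filtration of some length $c$, independent of $N$, with the following property. On each graded piece, the split centre $A_M$ acts by a character $\omega\chi_{t\xi'}$. Here $\omega$ is a complex character, and $\xi'$ is the orthogonal projection to $\mathfrak a_M^*$ of a Weyl conjugate $w\xi\neq\xi$. In particular, $\xi'\ne\xi$.

On $\tau_N$, the group $A_M$ acts by a character $\omega_0\chi_{t\xi}$. For each graded piece, the two characters differ at some element of $A_M$ by a power series of order at most 1. Hence $t^c\theta_N=0$. For $N>c$, this forces $\theta_N\equiv0$ modulo $t$, a contradiction. This proves (b).

**Step 4: the Jantzen length.** By (J2), (M2), part (a) and (2.1),
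$$\mu(\tau_\lambda)\approx\prod_{(b,j)\in\mathfrak u}\frac{b(\lambda)^2-j^2}{b(\lambda)^2-(j+1)^2}.\tag{5.2}$$
At $\lambda=(1+t)\nu$, this is a unit times $t^{d_0-d}$.

Apply (b) to $\bar P$, with $\xi=\nu$. Together with (J3), it shows that the order of the pole of $J_{P|\bar P}(\tau_{(1+t)\nu})$ lies between $0$ and $d_0$. Since $J_{\bar P|P}^{-1}=\mu\,J_{P|\bar P}$, part (c) follows. ∎

## 6. Generic representations: Theorems B and A

Let $\operatorname{char}F=0$ and let $G$ be quasi-split. We use the following properties of Shahidi's factors [Sh, Theorem 3.5 and §7]. Identities between $\gamma$-factors and local coefficients are understood up to nowhere vanishing entire functions.

**(S1)** If the generic representation $\tau$ has cuspidal support $(L,\sigma_{\lambda_0})$, then $\sigma$ is generic and
$$\gamma(s,\tau,r_b)=\prod_{a|_{\mathfrak z_M}=b}\gamma(s+a(\lambda_0),\sigma,r_a).$$
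Twisting $\tau$ by $\lambda$ translates $s$ by $b(\lambda)$.

**(S2)** For tempered $\tau$, the function $L(s,\tau,r_b)^{-1}$ is the numerator of $\gamma(s,\tau,r_b)$, and
$$\gamma(s,\tau,r_b)=\frac{L(1-s,\tau,r_{-b})}{L(s,\tau,r_b)},\qquad L(s,\tau,r_{-b})=\overline{L(\bar s,\tau,r_b)}.$$
If $\tau$ is unitary supercuspidal, all poles of its L-factors lie on $\operatorname{Re}s=0$.

**(S3)** The Whittaker functionals $\Omega_P(\lambda)$ on $i_P^G\tau_\lambda$ are entire and nowhere zero. They satisfy
$$\Omega_P=\prod_{b>_P0}\gamma(b(\lambda),\tau,r_b)\cdot\Omega_{\bar P}\circ J_{\bar P|P}.$$
Consequently $\mu_\alpha(\tau_\lambda)=\prod_{b\in\mathbb R\alpha^\vee}\gamma(b(\lambda),\tau,r_b)$.

**(S4)** [HO]. For tempered $\tau$, the L-factors are holomorphic on $\operatorname{Re}s>0$.

The next lemma is essentially the equal-parameter property in [HO, S2]. We derive the exact form that we need.

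**Lemma 6.1.** *Let $\sigma$ be a unitary generic supercuspidal representation of $L$. Then $\Phi=\{\alpha^\vee/k_\alpha:\alpha\in R\}$ is a crystallographic root system. We have $\gamma(s,\sigma,r_a)\approx s/(s-1)$ for $a\in\Phi$, and $\gamma(s,\sigma,r_a)\approx1$ otherwise. The reductive Lie algebra with Cartan subalgebra $\mathfrak l=\mathfrak z_L$ and roots $\Phi$, together with $e=0$, is a model for $(G,\sigma)$.*

*Proof.* By (S2), $\gamma(s,\sigma,r_a)\approx(s/(s-1))^{n_a}$ for integers $n_a=n_{-a}\ge0$. Comparing (S3) with (J4) shows that $n_a=1$ for $a\in\Phi$ and $n_a=0$ otherwise. The set $\Phi$ is reduced and $W(R)$-stable.

Let $a,b\in\Phi$ be distinct simple roots with $(a,b)<0$. Write $a=\alpha^\vee/k_\alpha$, and choose $\lambda_1\in\mathbb R\alpha$ with $a(\lambda_1)=1$. The generic subquotient of the representation of $L_\alpha$ induced from $\sigma_{\lambda_1}$ is square-integrable [Sh, Theorem 8.1]. By (S1), one of its $\gamma$-factors is, up to $\approx$,
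$$\prod_{b'\in\Phi\cap(b+\mathbb Ra)}\frac{s+b'(\lambda_1)}{s+b'(\lambda_1)-1}.$$
By (S4), this has no zero at $s=-b(\lambda_1)>0$. So some $b'$ satisfies $b'(\lambda_1)=b(\lambda_1)+1$. That is, $a+b\in\Phi$.

In a rank-two system every root is conjugate to a simple root. Thus $|a+b|$ equals $|a|$ or $|b|$, which says that one of the two Cartan numbers of $(a,b)$ is $-1$. Their product is an integer because $W(R)$ is a Weyl group. Hence both are integers, and $\Phi$ is crystallographic. Conditions (M1) and (M2) are now immediate. ∎

**Proof of Theorem B.** Use the model of Lemma 6.1 for the cuspidal support of $\tau$. By Theorem 2.2(a), $2\lambda_0$ is the neutral element of a triple in $\mathfrak m$. So the product in (S1) telescopes: for each fixed $b$,
$$\gamma(s,\tau,r_b)\approx\prod_{(b,j)\in\mathfrak h/\mathfrak m}\frac{s+j}{s-j-1}.\tag{6.1}$$
The zeros are at most $0$ and the poles are at least $1$, so nothing cancels. Therefore
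$$L(s,\tau,r_b)^{-1}\approx\prod_{(b,j)\in\mathfrak h/\mathfrak m}(s+j).\tag{6.2}$$

For holomorphy, (J1) reduces us to maximal $P$, where there is one variable. At real points, the assertion is Theorem 2.2(b) combined with (6.2). At other points, absorb the imaginary part of $\lambda$ into $\tau$.

Still assuming $P$ maximal, we check nonvanishing. If $\operatorname{Re}\lambda$ is in the open positive chamber, it follows from (S4) and (J3). Otherwise, compose the normalized operator with $\Omega_{\bar P}$. By (S2) and (S3), the result is a nonzero multiple of
$$\prod_{b>_P0}L(1-b(\lambda),\tau,r_{-b})^{-1}\cdot\Omega_P,$$
which is nonzero by (S4). This proves part 1.

Now let $P$ be arbitrary. By (6.2), the pole order in part 2 is the integer $d$ of Theorem 2.2(c). Thus $\ell\le d$. On the other hand, (S3) gives
$$\Omega_P\circ J(t)^{-1}=\prod_{b>_P0}\gamma\big((1+t)b(\nu),\tau,r_b\big)\cdot\Omega_{\bar P}.$$
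By (6.1), the right side has a pole of order exactly $d$. Hence $\ell\ge d$. ∎

This use of the local coefficient for the lower bound follows [CS].

**Proof of Theorem A.** Let $(L'',\sigma''_{\lambda''})$ be the cuspidal support of $\sigma'$, with $\sigma''$ unitary and $\lambda''$ real. Let $\mathfrak h$ be the model for $(G',\sigma'')$ given by Lemma 6.1. Let $\mathfrak l$ be the centralizer of $\mathfrak z_{L'}=\mathfrak z_L$ in $\mathfrak h$. By Theorem 2.2(a), applied to $\sigma'$, there is a triple $(e,h_e,f_e)$ in $\mathfrak l$ with $h_e=2\lambda''$.

Since $\sigma'$ is square-integrable, Heiermann's residue point criterion [He1], recalled in [He, Theorem 2.3], gives
$$\#\{a:a(\lambda'')=1\}-\#\{a:a(\lambda'')=0\}=\dim\mathfrak z_{L''}-\dim\mathfrak z_L,$$
where $a$ runs over the roots of $\mathfrak l$. The centralizer of the triple in $\mathfrak l$ has dimension
$$\dim\mathfrak l^{h_e=0}-\dim\mathfrak l^{h_e=2}=\dim\mathfrak z_L.$$
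So this centralizer is $\mathfrak z_L$. Hence $\mathfrak z_L$ is the centre of $\mathfrak l$, and $e$ is distinguished in $\mathfrak l$.

We claim that $(\mathfrak h,\mathfrak l,e)$ is a model for $(G,\sigma)$. The nonzero weights of $\mathfrak z_L$ are restrictions of real multiples of coroots, so they are real multiples of the $\alpha^\vee$. Also, $\mathfrak z_L\cap[\mathfrak h_\alpha,\mathfrak h_\alpha]$ lies in the span of the roots of $(L'_\alpha,L'')$, which meets $\mathfrak z_L$ in $\mathbb C\alpha$. This proves (M1).

The divisors of the factors $\mu_\alpha$ for different positive roots consist of non-parallel hyperplanes. Proportionality of the two $\mu$-functions and (J2) therefore give
$$\mu_\alpha(\sigma_\lambda)\approx\mu_\alpha(\sigma'_\lambda)\approx\Delta(h_e/2+\lambda,\mathfrak h_\alpha/\mathfrak l).$$
This proves (M2).

Apply Theorem 2.2 to $\tau$ with this model, and to $\tau'$ with the model for $(G',\sigma'')$. The two applications have the same $\mathfrak u$ and the same neutral element
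$$h_e+2\lambda_0=2(\lambda''+\lambda_0).$$
So they have the same integer $d$. Theorem 2.2(c) gives $\ell(I)\le d$, and the proof of Theorem B gives $\ell(I')=d$. ∎

## 7. Proof of Theorem C

Let $\tau$ be tempered, with $\phi$ and $\eta$ as in the definition of compatibility. Put
$$\mathfrak h=\hat{\mathfrak g}^{\eta(W_F)},\qquad\mathfrak l=\hat{\mathfrak l}^{\eta(W_F)},$$
and take the triple given by $\eta|_{SL_2}$.

The algebra $\mathfrak h$ is reductive because $\eta(W_F)$ is bounded. The subalgebra $\mathfrak l$ is the centralizer of $\mathfrak z_L$. Discreteness of $\eta$ says that the centralizer of the triple in $\mathfrak l$ is $\mathfrak z_L$. So $\mathfrak l$ has centre $\mathfrak z_L$, and $e$ is distinguished in it. Condition (M1) is inherited from $\hat{\mathfrak g}$.

For any tempered parameter $\psi$, and any sum $r$ of weight spaces $r_b$, the definition of the local L-factor gives
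$$L(s,\psi_\lambda,r)^{-1}\approx\prod_{(b,j)\in r^{\psi(W_F)}}\big(s+j+b(\lambda)\big).\tag{7.1}$$
Indeed, Frobenius eigenvalues of absolute value 1 other than 1 contribute no real zeros. By (7.1) and (2.1), condition (C2) implies (M2). So we have a model.

Conjugate $\phi$ so that equality holds in (C1), and let $h_\phi$ be its neutral element. Then
$$\phi(w)|w|^{h_\phi/2}=\eta(w)|w|^{h_e/2+\lambda_0}\qquad(w\in W_F).$$
On $\hat{\mathfrak g}$, both sides are decompositions into commuting elliptic and hyperbolic parts. By uniqueness of this decomposition, $\phi(w)$ acts as $\eta(w)$, and $h_\phi$ acts as $h=h_e+2\lambda_0$. Thus the pairs $(b,j)$ in (7.1) for $\phi$ and $r_{\bar P|P}$ are exactly the pairs $(b,j)\in\mathfrak u$ of Theorem 2.2.

**Part 1.** First let $\pi=\tau$ be tempered. Compatibility is preserved by passing to the groups $M_\alpha$ and by unitary unramified twists. By (J1), it suffices to treat a maximal parabolic subgroup at a real point. There the assertion is Theorem 2.2(b) combined with (7.1).

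In general, write $\pi$ as the Langlands quotient of $i_{P_1^M}^M\tau_\nu$, where $P_1^M$ has Levi factor $M_1$. Put $P_1=P_1^MU_P$ and $Q_1=P_1^MU_Q$. By (J2), $J_{Q|P}(\pi_\lambda)$ is the map induced on quotients by $J_{Q_1|P_1}(\tau_{\nu+\lambda})$. The restriction of $r_{Q|P}$ to ${}^LM_1$ is $r_{Q_1|P_1}$. So the tempered case proves the general one.

**Part 2.** By (7.1), only $r_{P|\bar P}$ contributes to the pole of $L(s,\phi_\nu,\mathrm{Ad})$ at $s=1$; the part $\hat{\mathfrak m}$ contributes nothing because $\phi$ is tempered. The integers $d,d_0$ are thus those of Theorem 2.2(c), and the inequalities follow.

If $\eta$ is trivial on $SL_2(\mathbb C)$, then $e=0$ and $\mathfrak l=\mathfrak z_L$. Condition (M2) then forces the roots of $\mathfrak h$ to be the $\alpha^\vee/k_\alpha$. For generic $\tau$ this is the model of Lemma 6.1, so the proof of Theorem B gives $\ell(I)=d$.

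**Part 3.** Keep the Langlands data $(P_1^M,\tau,\nu)$ of $\pi$. Let $P_2=M_2U_2$ be the parabolic subgroup of $G$ defined by $\nu$. Decompose the unitary representation of $M_2$ induced from $\tau$ as $\bigoplus_i\tau_i$. We prove that
$$i_P^G\pi\cong\bigoplus_i\big(\text{the Langlands quotient of }I(P_2,\tau_i,\nu)\big).\tag{7.2}$$

Choose a parabolic subgroup $S\subset P_2$ with Levi factor $M_1$, and put
$$S^-=(S\cap M_2)\bar U_2,\qquad T=P_1^MU_P,\qquad T^-=\overline{P_1^M}\,U_P.$$
Then $S\cap M=T\cap M$ and $S^-\cap M=T^-\cap M$. The two sides of (7.2) are the images of $J_{T^-|T}(\tau_\nu)$ and $J_{S^-|S}(\tau_\nu)$.

Let $N_{\cdot|\cdot}$ denote the entire normalized operators of part 1, for $\tau$ and its parameter $\psi$. At $\nu$, the operators $N_{T^-|T}$ and $N_{S^-|S}$ are nonzero multiples of the corresponding $J$, because $\nu$ is positive on the coroots involved.

By (J1), (5.2) and (7.1), the operators $N$ compose transitively up to a unit and a factor
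$$L(1,\psi_\lambda,r_{[\beta]})^{-1}$$
for each wall $\beta$ crossed twice. By hypothesis, this factor is nonzero at $\nu$ whenever $\beta$ is not a root of $M$.

No wall separating $S$ from $T$, or $S^-$ from $T^-$, belongs to $M$. So $N_{T|S}$ and $N_{S^-|T^-}$ are invertible at $\nu$, and there
$$N_{S^-|T^-}\,N_{T^-|T}\,N_{T|S}\in\mathbb C^\times N_{S^-|S}.$$
The two images are therefore isomorphic, which proves (7.2). ∎

**Example.** Both bounds in Theorem C(2) are attained, even when they differ. Let $G=Sp_{10}$ and $M=GL_1\times Sp_8$, in characteristic 0. Take the trivial character of $GL_1$ and the packet of $Sp_8$ with parameter $[1]+[3]+[5]$, trivial on $W_F$. At $\nu=1,2,3$, we have
$$(d,d_0)=(1,1),\ (1,1),\ (1,0).$$
The generic member has Jantzen length 1 at all three points. For the supercuspidal member, the only positive reducibility point is $3$, so its Jantzen lengths are $0,0,1$.
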